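\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremstar}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sT}{\mathscr{T}}
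\newcommand{\sU}{\mathscr{U}}
\newcommand{\sHom}{\mathscr{H}\!\mathit{om}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\sh}{\mathrm{sh}}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Flag}{Flag}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dft}{def}

\title[Rational Varieties without Full Exceptional Collections]
{Rational Varieties with Lefschetz Motive and\\ No Full Exceptional Collection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth projective rational variety that has no full exceptional collection, although its integral Chow motive is of Lefschetz type and its Grothendieck group has a numerically exceptional basis.

More generally, we attach to every smooth projective variety $S$ a rational variety that has a full exceptional collection if and only if $S$ does. As an application, each implication of the Dubrovin--Bayer conjecture reduces to rational varieties.

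The proof regrades a derived category by the weights of a torus action and then deforms it, so that a semiorthogonal component coming from the centre of a blowup becomes a direct factor.
\end{abstract}

\maketitle

\section{Introduction}

Does a smooth projective rational variety have a full exceptional collection as soon as its motive and its Euler form allow one? We show that the answer is no.

\begin{theoremstar}[Theorem \ref{thm:example}]
There is a smooth projective rational complex variety $Y$ such that:
\begin{enumerate}
\item the integral Chow motive of $Y$ is of Lefschetz type;
\item $K_0(Y)$ has a $\ZZ$-basis in which the Euler form is upper unitriangular;
\item every exceptional collection on $Y$ has length less than $\rk K_0(Y)$.
\end{enumerate}
In particular, $Y$ has no full exceptional collection.
\end{theoremstar}

A full exceptional collection implies (2), and it implies (1) with rational coefficients \cite{MT}. Conversely, full exceptional collections exist on rational surfaces \cite{Orl92}, on Fano threefolds without odd cohomology \cite{Cio}, and on projective toric varieties \cite{Kaw}. The closest negative results known to us are the following.
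\begin{itemize}
\item Kuznetsov \cite{Kuz} found a Fano variety with diagonal Hodge diamond and no full exceptional collection. The obstruction is torsion in $K_0$, so (1) and (2) both fail.
\item Vial \cite{Via} proved that most simply connected Dolgachev surfaces have no full exceptional collection. They satisfy (1), but they are not uniruled, and the obstruction is the failure of (2). This obstruction disappears when one point is blown up.
\item Barlow surfaces and Dolgachev surfaces of type $(2,3)$ satisfy (1) and (2), and some of them carry phantoms \cite{BBKS,CL}. They are expected to have no full exceptional collection, but this is open; see \cite[\S 1.7]{LZZ}.
\end{itemize}

One can of course blow up a projective space along a Dolgachev surface. The difficulty is that semiorthogonal decompositions do not have the Jordan--H\"older property, so an exceptional collection on a blowup need not be related to the centre in any way. Our main tool is a construction for which it has to be.

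\begin{theoremstar}[Theorem \ref{thm:main}]
For every smooth projective variety $S$ there is a smooth projective rational variety $Y$ whose derived category decomposes into copies of $\D(S)$ and exceptional objects, and which has a full exceptional collection if and only if $S$ has one.
\end{theoremstar}

\begin{remark}[Scope]
We do not obtain Fano examples, and we have not tried to minimize dimensions. The variety in the first theorem has dimension $135$. If (2) is not required, we find rational examples in all dimensions $\ge 36$. If rationality is not required, we find an example of dimension $5$.
\end{remark}

\subsection{The Conjectures of Lunts and Dubrovin}
Two conjectures predict which varieties have full exceptional collections.
\begin{itemize}
\item (\emph{Tate varieties}). Lunts conjectured that they are the varieties obtained from affine spaces by cutting and pasting \cite[Conjecture 1.2]{EL}. Lin, Zhang and Zhang \cite{LZZ} showed that this condition is not necessary: they constructed fourfolds with full exceptional collections that are irrational and whose integral motives are not of Lefschetz type. We do not decide whether Lunts's condition is sufficient. Our result shows that rationality together with a motive of Lefschetz type is not.
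\item (\emph{Quantum cohomology}). Dubrovin's conjecture, in the form given by Bayer \cite{Bay}, says that they are the varieties with generically semisimple big quantum cohomology. By Corollary \ref{cor:Dubrovin}, if one of the two implications holds for rational varieties, then it holds for all varieties.
\end{itemize}

\subsection{Regrading and Deformation}
The argument rests on three facts about exceptional objects.
\begin{enumerate}
\item They are equivariant for any action of $\GG_m$. Hence they survive when the weight is added to the cohomological degree.
\item They extend along deformations. After regrading, an operator of weight one can be added to the differential.
\item They are indecomposable. If the deformed category is a product, then an exceptional collection is distributed between the factors.
\end{enumerate}
The model is the Kronecker quiver with arrows $x,y$, which describes $\PP^1$. Placing $y$ in degree $-1$ and setting $dy=x$ disconnects the two vertices. We apply this to a conic $A\subset\PP^2$. The deformation makes the spaces of binary forms of odd degree acyclic, and so it disconnects the line bundle of degree one on $A$ from everything that comes from $\PP^2$.

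\subsection{Other Related Works}
Equivariance of exceptional objects was proved by Polishchuk \cite{Pol}, who also studied the specialization of the equivariant Euler form at roots of unity. Our deformation can be viewed as a categorical version of that specialization at $-1$. Seidel \cite{Sei} proved equivariance for rigid modules over weight-graded $A_\infty$-algebras and combined it with changes of grading. The regrading is the shift of grading of \cite[Appendix A]{AG}, often called shearing. The operator that we add is a divided difference, and taking its cohomology resembles the Duflo--Serganova functor \cite{DS}. Deformations of exceptional collections on varieties are treated in \cite{Hu}. We prove the versions of these facts that we use.

\subsection{Notation and Convention}
\begin{itemize}[leftmargin=*]
\item (\emph{Varieties}). Varieties are smooth and projective over $\CC$, and $\D(X)$ is the bounded derived category of coherent sheaves. The bundle $\PP(\sF)$ parametrizes lines in $\sF$. Functors are derived. We freely use the projective bundle and blowup formulas, both for derived categories \cite{Orl92} and for integral Chow motives. A motive is of \emph{Lefschetz type} if it is a finite sum of powers of the Lefschetz motive.
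\item (\emph{Algebras}). A dg algebra $\Lambda$ is \emph{proper} if its total cohomology is finite-dimensional, and \emph{smooth} if it is perfect as a bimodule. Modules are right modules, and $\Perf(\Lambda)$ is the category of perfect ones. The cohomological degree of $a$ is $|a|$.
\item (\emph{Exceptional collections}). A sequence $E_1,\dots,E_\ell$ is \emph{exceptional} if $\RHom(E_i,E_i)=\CC$ and $\RHom(E_i,E_j)=0$ for $i>j$. It is \emph{full} if it generates the category.
\item (\emph{Lattices}). For a free abelian group with a bilinear form $\chi$, the notation $\langle L_1,\dots,L_k\rangle$ means a direct sum decomposition with $\chi(L_i,L_j)=0$ for $i>j$. A basis $v_1,\dots,v_k$ is \emph{exceptional} if $\chi(v_i,v_i)=1$ and $\chi(v_i,v_j)=0$ for $i>j$.
\end{itemize}

\section{Exceptional Collections and Weighted Algebras}

\subsection{The Defect}
Let $\Lambda$ be a smooth and proper dg algebra. Let $h(\Lambda)$ be the total dimension of its Hochschild homology, and let $\ell(\Lambda)$ be the largest length of an exceptional collection in $\Perf(\Lambda)$. Since $h$ is additive in semiorthogonal decompositions, the \emph{defect}
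$$\dft(\Lambda)=h(\Lambda)-\ell(\Lambda)$$
is non-negative. We use the same notation for a variety $X$, with $\D(X)$ in place of $\Perf(\Lambda)$. In that case $h(X)$ is the total Betti number.

\begin{definition}
We write $\Lambda\succeq\Lambda'$ if both of the following hold:
\begin{enumerate}
\item $\dft(\Lambda)\ge\dft(\Lambda')$;
\item if $\Perf(\Lambda)$ has a full exceptional collection, then so does $\Perf(\Lambda')$.
\end{enumerate}
This relation is transitive. We also use it for varieties.
\end{definition}

\begin{lemma}\label{lem:product}
If $\Lambda'$ and $\Lambda''$ are smooth and proper, then $\Lambda'\times\Lambda''\succeq\Lambda'$.
\end{lemma}

\begin{proof}
An exceptional object is indecomposable, so it lies in one factor. Hence $\ell$ and $\dft$ are additive for products, and a full collection splits into full collections of the factors.
\end{proof}

\begin{lemma}\label{lem:field}
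Let $\Lambda$ be proper and let $K/\CC$ be a field extension. If $\Perf(\Lambda\otimes K)$ has an exceptional collection over $K$, then $\Perf(\Lambda)$ has one of the same length. If the first is full, the second can be taken to be full.
\end{lemma}

\begin{proof}
The category $\Perf(\Lambda\otimes K)$ is the filtered colimit of the categories $\Perf(\Lambda\otimes C)$, where $C\subset K$ runs over the finitely generated subalgebras \cite[\S 2]{TV}. The objects therefore descend to some $C$. Their $\RHom$ complexes are perfect over $C$, so after localizing $C$ they are $C$ or $0$ as required. Fullness means that $\Lambda\otimes K$ is obtained from the objects by finitely many shifts, cones and retracts, and this descends after enlarging $C$. Now specialize at a closed point of $\operatorname{Spec} C$.
\end{proof}

For the rest of this section, $R=\CC[[t]]$ and $K=\CC((t))$.

\begin{lemma}\label{lem:extension}
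If $0\to\sF'\to\sF\to\sF''\to0$ is an exact sequence of vector bundles on a variety, then $\PP(\sF'\oplus\sF'')\succeq\PP(\sF)$.
\end{lemma}

\begin{proof}
Multiplying the extension class by $t$ gives a smooth projective $R$-scheme with special fibre $\PP(\sF'\oplus\sF'')$ and generic fibre $\PP(\sF)_K$. An exceptional object on the special fibre has $\Ext^2=0$. It therefore lifts to all infinitesimal neighbourhoods, and then to a perfect complex over $R$ by Grothendieck existence \cite[\S 3]{Lie}. By Nakayama's lemma, the lifts of an exceptional collection form an exceptional collection over $R$.

If the original collection is full, a perfect complex orthogonal to the lifts vanishes on the special fibre, and hence everywhere. So the lifts generate, and they still do so on the generic fibre. Both varieties have the same value of $h$, and Lemma \ref{lem:field} completes the proof.
\end{proof}

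\subsection{Weighted Algebras and Skew Differentials}

\begin{definition}\label{def:weighted}
A \emph{weighted triangular algebra} is a proper dg algebra $\Lambda$ together with:
\begin{enumerate}
\item a decomposition $\Lambda=\bigoplus_{w\in\ZZ}\Lambda_w$ into subcomplexes, almost all zero, with $\Lambda_v\Lambda_w\subset\Lambda_{v+w}$;
\item closed orthogonal idempotents $e_1,\dots,e_n$ of degree zero and with sum $1$, such that $e_i\Lambda e_j=0$ for $j>i$ and each $e_i\Lambda e_i$ is smooth and contained in $\Lambda_0$.
\end{enumerate}
We write $w(a)$ for the weight of a homogeneous element $a$. A \emph{skew differential} is a chain map $\delta\colon\Lambda\to\Lambda$ of degree $0$ and weight $1$ such that
$$\delta^2=0,\qquad \delta(e_i)=0,\qquad \delta(ab)=\delta(a)b+(-1)^{w(a)}a\,\delta(b).$$
\end{definition}

The category $\Perf(\Lambda)$ is glued from the categories $\Perf(e_i\Lambda e_i)$ along perfect bimodules. Hence $\Lambda$ is smooth \cite{LS}, and
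\begin{equation}\label{eqn:h}
h(\Lambda)=\sum\nolimits_i h(e_i\Lambda e_i).
\end{equation}

\begin{notation}\label{not:shear}
For homogeneous $a,b\in\Lambda$, set
$$\|a\|=|a|+w(a),\qquad a*b=(-1)^{w(a)|b|}ab,\qquad \delta'(a)=(-1)^{|a|}\delta(a).$$
The product $*$ is associative. For this product and the grading $\|\cdot\|$, the operators $d$ and $\delta'$ are anticommuting derivations of degree one and square zero. We obtain dg algebras
$$\Lambda^{\sh}=(\Lambda,*,d),\qquad \Lambda^\delta=(\Lambda,*,d+\delta'),\qquad \Lambda_R=(\Lambda\otimes R,*,d+t\delta').$$
The finite filtration by weight shows that $\Lambda^\delta$ is proper and that the total cohomology of $\Lambda_R$ is finitely generated over $R$. The algebras $e_i\Lambda e_i$ have weight zero, so they are unchanged. Thus $\Lambda^\delta$ is smooth, and $h(\Lambda^\delta)=h(\Lambda)$ as in \eqref{eqn:h}.
\end{notation}

\begin{example}\label{eg:difference}
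Consider a polynomial ring in cohomological degree zero, with weights assigned to the variables. Suppose that $x$ has weight $0$, that $y$ has weight $-1$, and that all other variables have even weight. Let $\sigma$ be the automorphism that changes the sign of $y$, so that $\sigma f=(-1)^{w(f)}f$. Put
\begin{equation}\label{eqn:delta}
\delta(f)=\frac{x}{2y}\,(f-\sigma f).
\end{equation}
This operator kills the monomials that are even in $y$ and multiplies the others by $x/y$. It has weight one and square zero, and $\delta(fg)=\delta(f)g+\sigma(f)\delta(g)$.
\end{example}

\subsection{Transport of Exceptional Collections}
Let $\Lambda$ be a weighted triangular algebra with a skew differential $\delta$. A \emph{weighted module} is a dg module with a compatible weight grading. We write $M(v)$ for a shift of the weights, and $\RHom^{\rm wt}$ for weight-preserving derived morphisms. The first lemma is a version of the results of \cite{Pol,Sei}.

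\begin{lemma}\label{lem:gradable}
Every exceptional object $E\in\Perf(\Lambda)$ underlies a compact object of the derived category of weighted modules.
\end{lemma}

\begin{proof}
Let $C=\CC[z^{\pm1}]$. The weights define an action of $\GG_m$ on $\Lambda$, and hence an automorphism $\alpha$ of $\Lambda\otimes C$. Put $E_C=E\otimes C$. The complex $H=\RHom(E_C,\alpha^*E_C)$ is perfect over $C$, and its fibre at $z=1$ is $\CC$. The cone of the evaluation map
$$H\otimes_C E_C\longrightarrow\alpha^*E_C$$
is perfect over $C$ and vanishes at $z=1$. So near $z=1$ the complex $H$ is a line bundle and evaluation is an isomorphism. The subgroup $\{z\in\CC^*\mid z^*E\simeq E\}$ thus contains a nonempty Zariski open set, and it equals $\CC^*$. Repeating the argument at every point, we find that $H$ is a line bundle on $\GG_m$ and that evaluation is an isomorphism.

A trivialization of $H$ gives an isomorphism $E_C\simeq\alpha^*E_C$, which we normalize to be the identity at $z=1$. The failure of the cocycle condition is a unit on $\GG_m\times\GG_m$ that equals $1$ on $\GG_m\times1$ and on $1\times\GG_m$. Such a unit is $1$. No higher coherence conditions arise, since $E$ has no negative self-extensions. By flat descent, $E$ comes from a $\GG_m$-equivariant module, that is, from a weighted one.

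For any weighted module $M$, the complex $\RHom^{\rm wt}(E,M)$ is a functorial retract of
$$\RHom^{\rm wt}\Big(E,\bigoplus\nolimits_v M(v)\Big)\simeq\RHom(E,M).$$
The right-hand side commutes with direct sums in $M$. So $E$ is compact as a weighted module.
\end{proof}

\begin{lemma}\label{lem:perfect}
A dg $\Lambda_R$-module $M$ whose total cohomology is finitely generated over $R$ is perfect.
\end{lemma}

\begin{proof}
The subcomplexes $M_{\le i}=\bigoplus_{j\le i}Me_j$ are submodules. We prove the claim for modules with $M=M_{\le i}$ by induction on $i$, the case $i=0$ being trivial.

Let $B_i=e_i\Lambda e_i\otimes R$, which is a quotient of $\Lambda_R$. The module $M/M_{\le i-1}$ is a $B_i$-module and is perfect over $R$. Since $B_i$ is smooth over $R$, it is perfect over $B_i$ \cite[\S 2]{TV}. By induction, the $\Lambda_R$-modules $M_{\le i-1}$ and $(e_i\Lambda_R)_{\le i-1}$ are perfect. Hence so is $B_i=e_i\Lambda_R/(e_i\Lambda_R)_{\le i-1}$, and therefore so is $M$.
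\end{proof}

\begin{proposition}\label{prop:transport}
We have $\Lambda\succeq\Lambda^\delta$.
\end{proposition}

\begin{proof}
Let $E_1,\dots,E_\ell$ be an exceptional collection in $\Perf(\Lambda)$. Since $h(\Lambda)=h(\Lambda^\delta)$, it is enough to construct an exceptional collection of length $\ell$ in $\Perf(\Lambda^\delta)$ that is full if the given one is.

\smallskip
\emph{Step 1: Regrading.} By Lemma \ref{lem:gradable}, we may regard the $E_i$ as compact weighted modules. For such modules,
\begin{equation}\label{eqn:weights}
\RHom(E_i,E_j)=\bigoplus\nolimits_v\RHom^{\rm wt}(E_i,E_j(v)).
\end{equation}
The formulas $\|m\|=|m|+w(m)$ and $m*a=(-1)^{w(m)|a|}ma$ define an equivalence $M\mapsto M^{\sh}$ between the derived categories of weighted modules over $\Lambda$ and over $\Lambda^{\sh}$. It sends $\Lambda$ to $\Lambda^{\sh}$, and it sends $M(v)$ to a cohomological shift of $M^{\sh}(v)$. Hence the $E_i^{\sh}$ are perfect. By \eqref{eqn:weights}, the total dimensions of the $\Ext$ groups are unchanged, so the $E_i^{\sh}$ form an exceptional collection.

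Suppose that the $E_i$ are full. Then a weighted module orthogonal to all $E_i(v)$ is zero, so $\Lambda$ lies in the thick subcategory that they generate. Therefore the $E_i^{\sh}$ are full.

\smallskip
\emph{Step 2: Lifting one object.} Let $(P,d_P)$ be a semifree resolution of $E_i^{\sh}$. Since $P$ is free as a graded module, there is an operator $\partial$ of degree one on $P$ with
$$\partial(p*a)=\partial(p)*a+(-1)^{\|p\|}p*\delta'(a).$$
Let $P[[t]]$ be formed in each degree separately. The operator $\nabla=d_P+t\partial$ on $P[[t]]$ satisfies the Leibniz rule over $\Lambda_R$, and $\nabla^2\equiv0$ modulo $t$.

For any $\nabla$ that lifts $d_P$ and satisfies this Leibniz rule, $\nabla^2$ is $\Lambda_R$-linear. Suppose that $\nabla^2\equiv t^k\psi$ modulo $t^{k+1}$, where $k\ge1$. The identity $[\nabla,\nabla^2]=0$ shows that $\psi$ is a closed $\Lambda^{\sh}$-linear endomorphism of $P$ of degree two. As $\Ext^2(P,P)=0$, we can write $\psi=-[d_P,\eta]$ with $\eta$ linear of degree one. Then $(\nabla+t^k\eta)^2\equiv0$ modulo $t^{k+1}$.

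In the limit we obtain a dg $\Lambda_R$-module $M_i$ without $t$-torsion, with $M_i/t=P$. As a complex of vector spaces, $P$ contracts onto its finite-dimensional cohomology. The homological perturbation lemma converges $t$-adically, and it shows that $M_i$ is homotopy equivalent over $R$ to a finite complex of free modules of finite rank. By Lemma \ref{lem:perfect}, $M_i$ is perfect.

\smallskip
\emph{Step 3: The generic fibre.} The complexes $\RHom(M_i,M_j)$ are perfect over $R$, with derived reductions $\RHom(E_i^{\sh},E_j^{\sh})$. By Nakayama's lemma, the $M_i$ form an exceptional collection over $R$, so they generate an admissible subcategory of $\Perf(\Lambda_R)$. If the $E_i$ are full, an object of its orthogonal has zero reduction and finitely generated cohomology, so it vanishes.

Hence the $M_i\otimes_RK$ form an exceptional collection over $K$, which is full if the given one is. The map $a\mapsto t^{w(a)}a$ is an isomorphism $\Lambda^\delta\otimes K\simeq\Lambda_R\otimes_RK$. We conclude by Lemma \ref{lem:field}.
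\end{proof}

\section{Reduction to Rational Varieties}

In \S\ref{sec:construction} we state the reduction theorem and construct the variety $Y$. The two applications of Proposition \ref{prop:transport} that the proof needs are given in \S\ref{sec:divisor} and \S\ref{sec:projective}.

\subsection{The Construction}\label{sec:construction}
We fix a smooth conic $A\subset\PP^2$.

\begin{theorem}\label{thm:main}
Let $S\subset\PP^N$ be a variety of dimension $s$, with $0<s<N$. Let $Z=\Flag(1,s+1;N+1)$, and let $m\ge2\dim Z$ be a power of two. Then there is a rational variety $Y$ of dimension $m+s+2$ such that:
\begin{enumerate}
\item\label{main-1} $\D(Y)$ has a semiorthogonal decomposition into copies of $\D(S)$ and exceptional objects;
\item\label{main-2} the integral Chow motive of $Y$ is a sum of Lefschetz twists of the motives of $S$ and of a point;
\item\label{main-3} $Y\succeq S$.
\end{enumerate}
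In particular, $Y$ has a full exceptional collection if and only if $S$ has one.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}, Part 1]
Embed $S$ in $Z$ by sending a point to the flag formed by the point and its embedded tangent space. Let $\sN$ be the normal bundle. If $\sU_1\subset\sU_{s+1}$ are the tautological bundles, then the bundle
$$\sT=\sHom(\sU_1,\sU_{s+1}/\sU_1)$$
on $Z$ restricts to $T_S$. The tangent bundle $T_Z$ is globally generated and $m\ge\dim Z+\rk T_Z$. Hence $m$ general sections give an exact sequence of vector bundles
$$0\to\sK\to\sO_Z^{m}\to T_Z\to0.$$

Let $Z'=\PP_Z(\sK\oplus\sT\oplus\sO_Z)$, and embed $S$ in $Z'$ through the section $\PP(\sO_Z)$. The normal bundle of $S$ in $Z'$ is $\sN\oplus\sK|_S\oplus T_S$, which has rank $m$. Define
$$X=\Bl_S(Z'),\qquad E=\PP_S(\sN\oplus\sK|_S\oplus T_S)\subset X,\qquad Y=\Bl_{E\times A}(X\times\PP^2),$$
where $E$ is the exceptional divisor.

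The variety $Z'$ is rational of dimension $m+s$. Its motive is of Lefschetz type, and it has a full exceptional collection \cite{Kap,Orl92}. So $Y$ is rational of the stated dimension, and \eqref{main-1} and \eqref{main-2} follow from the blowup and projective bundle formulas.

Let $\sM$ be the kernel of the surjection $\sO_S^m\to T_Z|_S\to\sN$. We have exact sequences
$$0\to\sK|_S\to\sM\to T_S\to0,\qquad 0\to\sM\to\sO_S^m\to\sN\to0.$$
Two applications of Lemma \ref{lem:extension} give
\begin{equation}\label{eqn:chain}
E\ \succeq\ \PP_S(\sN\oplus\sM)\ \succeq\ S\times\PP^{m-1}.
\end{equation}
It remains to compare $Y$ with $E$, and $S\times\PP^{m-1}$ with $S$.
\end{proof}

\subsection{Splitting off a Divisor}\label{sec:divisor}

\begin{proposition}\label{prop:divisor}
Let $E$ be a smooth divisor in a variety $X$. Then $\Bl_{E\times A}(X\times\PP^2)\succeq E$.
\end{proposition}

\begin{proof}
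Let $\pi\colon Y\to X\times\PP^2$ be the blowup, and let $\iota$ be the inclusion of its centre. Let $\Psi\colon\D(E\times A)\to\D(Y)$ be pullback to the exceptional divisor followed by pushforward to $Y$. The centre has codimension two, so $\pi^*$ and $\Psi$ are fully faithful and
\begin{equation}\label{eqn:Orlov}
\D(Y)=\big\langle\pi^*\D(X\times\PP^2),\ \Psi\D(E\times A)\big\rangle,\qquad
\RHom(\pi^*F,\Psi G)=\RHom(\iota^*F,G).
\end{equation}
These statements also hold over every open subset of $X$.

\smallskip
\emph{Step 1: An algebra for $Y$.} Choose coordinates $a,b,c$ on $\PP^2$ and $x,y$ on $A\simeq\PP^1$ such that restriction to $A$ is
$$\nu\colon\CC[a,b,c]\to\CC[x,y],\qquad (a,b,c)\mapsto(x^2,xy,y^2).$$
Let $\sO_A(1)$ denote the line bundle of degree one. Consider the sheaves
$$(T_1,\dots,T_5)=\big(\pi^*\sO_{\PP^2}(-2),\ \pi^*\sO_{\PP^2}(-1),\ \sO_Y,\ \Psi(\sO_E\boxtimes\sO_A),\ \Psi(\sO_E\boxtimes\sO_A(1))\big),$$
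and put $T=\bigoplus T_i$ and $(n_1,\dots,n_5)=(-4,-2,0,0,1)$.

Let $g\colon Y\to X$ be the projection. By \eqref{eqn:Orlov} and the cohomology of line bundles on $\PP^2$ and $\PP^1$, the complex $\sQ=g_*\sHom(T,T)$ is concentrated in degree zero. It is therefore an ordinary sheaf of algebras. Its entry $\sQ_{ij}=g_*\sHom(T_j,T_i)$ is zero for $j>i$, and for $j\le i$ it is
$$\sQ_{ij}=\begin{cases}\sO_X\otimes\CC[a,b,c]_{i-j}&\text{if } i\le3,\\ \sO_E\otimes\CC[x,y]_{n_i-n_j}&\text{if } i\ge4.\end{cases}$$
Subscripts here denote polynomial degree. The product is matrix multiplication, using $\sO_X\to\sO_E$ and $\nu$ where necessary.

Let $\sG$ be the sum of $\dim X+1$ consecutive powers of a very ample line bundle. Then $\sG$ generates $\D(X)$ and $\sG|_E$ generates $\D(E)$ \cite[Theorem 4]{Orl09}. By \eqref{eqn:Orlov}, the object $T\otimes g^*\sG$ generates $\D(Y)$. Hence $\D(Y)\simeq\Perf(\Lambda)$, where $\Lambda$ is the \v{C}ech dg algebra of $\sHom(\sG,\sG)\otimes\sQ$ for a finite affine cover of $X$. Let $B_X$ and $B_E$ be the \v{C}ech dg algebras of $\sHom(\sG,\sG)$ and of its restriction to $E$. Then $\Lambda$ is obtained from the matrix above by replacing $\sO_X$ with $B_X$ and $\sO_E$ with $B_E$. Both algebras are smooth and proper, and $\Perf(B_E)\simeq\D(E)$.

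\smallskip
\emph{Step 2: The skew differential.} Give $B_X$ and $B_E$ weight zero, and put
$$w(x)=w(a)=0,\qquad w(y)=w(b)=-1,\qquad w(c)=-2.$$
The map $\nu$ preserves weights, so $\Lambda$ is a weighted triangular algebra. Let $\sigma$ act by $(-1)^w$. Following Example \ref{eg:difference}, define
$$\delta=\frac{a}{2b}(1-\sigma)\ \text{ on }\CC[a,b,c],\qquad \delta=\frac{x}{2y}(1-\sigma)\ \text{ on }\CC[x,y].$$
Both operators preserve polynomial degree. They satisfy $\nu\delta=\delta\nu$, because $\nu(a)/\nu(b)=x/y$. Acting on the polynomial factor of each entry, they define a skew differential on $\Lambda$.

\smallskip
\emph{Step 3: The splitting.} For odd $n$, the operator $\delta$ maps the monomials $x^{n-k}y^k$ with $k=1,3,\dots,n$ bijectively to those with $k=0,2,\dots,n-1$. So $(\CC[x,y]_n,\delta)$ is acyclic.

For $j\le4$, the number $n_5-n_j$ is odd. The complex $e_5\Lambda^\delta e_j$ is therefore the tensor product of $B_E$ with an acyclic complex. Also, $e_j\Lambda^\delta e_5=0$. Thus the inclusion of dg algebras
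$$(1-e_5)\Lambda^\delta(1-e_5)\times e_5\Lambda^\delta e_5\ \subset\ \Lambda^\delta$$
is a quasi-isomorphism, and the second factor is $B_E$. Proposition \ref{prop:transport} and Lemma \ref{lem:product} give $\Lambda\succeq\Lambda^\delta\succeq B_E$.
\end{proof}

\subsection{Removing the Projective Space}\label{sec:projective}

\begin{lemma}\label{lem:projective}
If $m$ is a power of two, then $S\times\PP^{m-1}\succeq S$ for every variety $S$.
\end{lemma}

\begin{proof}
Choose a dg algebra $B$ with $\Perf(B)\simeq\D(S)$. Let $\mathbf k$ be a list of positive integers with sum $m$, and let $\CC[\mathbf k]$ be the polynomial ring whose variables have the polynomial degrees listed in $\mathbf k$. Form the triangular matrix algebra
$$Q(\mathbf k)=\bigoplus_{1\le j\le i\le m}\CC[\mathbf k]_{i-j},$$
placed in cohomological degree zero. By Beilinson's theorem, $\D(S\times\PP^{m-1})\simeq\Perf(B\otimes Q(1,\dots,1))$. At the other extreme, $Q(m)=\CC^m$. We claim that
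\begin{equation}\label{eqn:merge}
B\otimes Q(k,k,\mathbf k')\ \succeq\ B\otimes Q(2k,\mathbf k').
\end{equation}
Since $m$ is a power of two, repeated merging of equal entries leads from $(1,\dots,1)$ to $(m)$. So the claim and Lemma \ref{lem:product} imply the result.

Let $\Lambda$ be the left-hand side of \eqref{eqn:merge}. Call the first two variables $x,y$ and the remaining ones $\mathbf u$. Give $y$ weight $-1$, give $B$ and the other variables weight zero, and define $\delta$ by \eqref{eqn:delta}. It maps the monomials that are odd in $y$ bijectively to those that are even in $y$ and divisible by $x$. The monomials of neither kind span the subring $\CC[y^2,\mathbf u]$.

Hence $\Lambda^\delta$ is quasi-isomorphic to its subalgebra $\Lambda'$ defined by this subring. The algebra $\Lambda'$ differs from $B\otimes Q(2k,\mathbf k')$ only in that the variable $z=y^2$ has cohomological degree $-2$. Give $\Lambda'$ a new weight grading, in which $z$ has weight $2$ and everything else has weight zero. With the zero skew differential, Notation \ref{not:shear} turns $\Lambda'$ into $B\otimes Q(2k,\mathbf k')$. Applying Proposition \ref{prop:transport} twice proves \eqref{eqn:merge}.
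\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, Part 2]
Proposition \ref{prop:divisor}, the relations \eqref{eqn:chain} and Lemma \ref{lem:projective} give
$$Y\succeq E\succeq S\times\PP^{m-1}\succeq S.$$
This is \eqref{main-3}. The last assertion follows from \eqref{main-1} and \eqref{main-3}.
\end{proof}

\section{Applications}

\subsection{Dolgachev Surfaces}
In this subsection and the next, $S$ is a Dolgachev surface of type $(2,5)$. This is a minimal elliptic surface over $\PP^1$ with $p_g=q=0$ and exactly two multiple fibres, of multiplicities $2$ and $5$. We use the following known facts.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} The surface $S$ is simply connected, and $\Pic(S)$ is unimodular of signature $(1,9)$. There is a primitive class $f$ with $f^2=0$ such that the general fibre has class $10f$ and $K_S=3f$; see \cite{FM}.
\item\label{D2} We have $\mathrm{CH}_0(S)=\ZZ$ \cite{BKL}. Since $\Pic(S)$ is torsion-free, the integral Chow motive of $S$ is of Lefschetz type \cite[\S 2]{GO}. The group $K_0(S)$ is free of rank $h(S)=12$.
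\item\label{D3} There is no numerically exceptional collection of length $12$ on $S$. Indeed, by \cite[\S 3]{Via}, a minimal surface of Kodaira dimension one with $p_g=q=0$ has one only if its multiplicities are $(2,3)$, $(2,4)$, $(3,3)$ or $(2,2,2)$.
\end{enumerate}
In particular, $\dft(S)>0$.

\begin{corollary}\label{cor:36}
For every $n\ge36$ there is a rational variety of dimension $n$ whose integral motive is of Lefschetz type and whose defect is positive. It has no full exceptional collection.
\end{corollary}

\begin{proof}
Embed $S$ in $\PP^5$. Since $\dim\Flag(1,3;6)=11$, Theorem \ref{thm:main} applies with $m=32$ and gives a variety $Y$ of dimension $36$. By Lemma \ref{lem:projective}, we have $Y\times(\PP^1)^{n-36}\succeq Y\succeq S$.
\end{proof}

\subsection{Numerically Exceptional Bases}
We now remove the numerical obstruction \ref{D3} while keeping the defect positive.

\begin{notation}
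Let $N$ be a unimodular symmetric lattice with a characteristic vector $\kappa$. Let $L(N,\kappa)$ be the group of triples $v=(r,c,s)\in\ZZ\oplus N\oplus\frac12\ZZ$ with $s-\frac12c^2\in\ZZ$, equipped with the form
$$\chi(v,v')=rr'+rs'+r's-c\cdot c'-\tfrac12\,\kappa\cdot(rc'-r'c).$$
We put $\rk v=r$. For odd $e$, let $L_e=L(\Pic(S),ef)$, and call its form $\chi_e$. By Riemann--Roch, the Chern character identifies $K_0(S)$ with $L_3$.

For $v\in K_0(S)$ and $i=0,1$, we write $v^i=v\boxtimes\sO(i)\in K_0(S\times\PP^1)$. Finally, define
$$\varphi\colon K_0(S)\to K_0(S),\qquad \varphi(r,c,s)=(0,-rf,-f\cdot c).$$
\end{notation}

\begin{lemma}\label{lem:lattices}
The following hold.
\begin{enumerate}
\item\label{lat-1} The lattice $L_{-1}$ has an exceptional basis.
\item\label{lat-2} Let $e$ be odd. A lattice $\langle\ZZ\varepsilon,L_e\rangle$ with $\chi(\varepsilon,\varepsilon)=1$ and $\chi(\varepsilon,-)=\pm\rk$ on $L_e$ has an exceptional basis.
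\item\label{lat-3} We have $K_0(S\times\PP^1)=\langle L',L''\rangle$, where
$$L'=\{u^0+(\varphi u)^1\}\simeq L_7,\qquad L''=\{v^1+(\varphi v)^0\}\simeq L_{-1}.$$
The isomorphisms are given by the parameters $u$ and $v$, and they preserve the rank.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{lat-1} Let $\kappa$ be a primitive isotropic characteristic vector in a unimodular lattice $N$ of signature $(1,9)$. Choose $u$ with $u\cdot\kappa=1$. Then $u^2$ is odd, so after adding a multiple of $\kappa$ we may assume that $u^2=-1$. The orthogonal complement of $\ZZ u\oplus\ZZ\kappa$ is even, unimodular and negative definite of rank $8$, so it is $E_8(-1)$. Thus the pair $(N,\kappa)$ is unique up to isometry. It follows that $L_{-1}$ is the Grothendieck group of $\PP^2$ blown up at nine points, which has an exceptional basis.

\eqref{lat-2} Put $N=\Pic(S)\oplus\ZZ\xi$ with $\xi^2=-1$, and let $\kappa=ef+\xi$. Sending $\varepsilon$ to $\mp(0,\xi,-\frac12)$ identifies the given lattice with $L(N,\kappa)$. The vector $\kappa$ is characteristic of square $-1$. So $N=\ZZ\kappa\oplus\kappa^\perp$, where $\kappa^\perp$ is the unique even unimodular lattice of signature $(1,9)$. The same description holds for the canonical class of $\PP^2$ blown up at ten points. Hence $L(N,\kappa)$ is the Grothendieck group of that surface. (This case is also covered by the results of \cite{Via} on non-minimal surfaces.)

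\eqref{lat-3} Let $\omega(v,v')=f\cdot(rc'-r'c)$. This form is skew-symmetric, and $\chi_{e-4}=\chi_e+2\omega$. The definitions give
$$\chi_3(\varphi v,v')=\chi_3(v',\varphi v)=\omega(v,v'),\qquad \chi_3(\varphi v,\varphi v')=0,\qquad \varphi^2=0.$$
On $S\times\PP^1$ we have
$$\chi(u^i,v^i)=\chi_3(u,v),\qquad \chi(u^0,v^1)=2\chi_3(u,v),\qquad \chi(u^1,v^0)=0.$$
So the form on $L'$ is $\chi_3-2\omega=\chi_7$, and the form on $L''$ is $\chi_3+2\omega=\chi_{-1}$. Moreover,
$$\chi\big(v^1+(\varphi v)^0,\ u^0+(\varphi u)^1\big)=\omega(u,v)+\omega(v,u)=0.$$
Since $\varphi^2=0$, the two sublattices are complementary.
\end{proof}

Let $X$ be the blowup of $S\times\PP^1$ at two points outside the divisor $S=S\times\{0\}$. Define the fivefold
$$V=\Bl_{S\times A}(X\times\PP^2).$$

\begin{proposition}\label{prop:fivefold}
The integral motive of $V$ is of Lefschetz type, $K_0(V)$ has an exceptional basis, and $\dft(V)>0$.
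\end{proposition}

\begin{proof}
The first assertion follows from \ref{D2}. The last follows from \ref{D3}, because $V\succeq S$ by Proposition \ref{prop:divisor}.

We first find an exceptional basis of $K_0(X)$. Let $F_1,F_2\simeq\PP^2$ be the exceptional divisors of $X$, and put $\eta_i=[\sO_{F_i}(-2)]$ and $\varepsilon_i=[\sO_{F_i}(-1)]$. By the blowup formula and Lemma \ref{lem:lattices}.\eqref{lat-3},
$$K_0(X)=\langle\eta_1,\eta_2,\varepsilon_1,\varepsilon_2,L',L''\rangle,$$
and $\chi(\varepsilon_i,-)=-\rk$ on $L'\oplus L''$. Let $p\in K_0(S)$ be the class of a point. Since $\varphi p=0$, the class $p^0$ lies in $L'$, and $\chi(p^0,-)=\rk$ on $L'$. Therefore $\varepsilon=\varepsilon_2+p^0$ satisfies $\chi(\varepsilon,L')=0$ and $\chi(\varepsilon,\varepsilon)=1$, and
$$K_0(X)=\langle\eta_1,\eta_2,\varepsilon_1,L',\varepsilon,L''\rangle.$$
By Lemma \ref{lem:lattices}, both $\langle\varepsilon_1,L'\rangle$ and $L''$ have exceptional bases. So $K_0(X)$ has an exceptional basis containing $\varepsilon$. As $F_2$ is disjoint from $S$, we have $\varepsilon|_S=p$.

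It follows that $K_0(X\times\PP^2)$ has an exceptional basis containing $\tilde\varepsilon=\varepsilon\boxtimes\sO$. By mutating the later members to the left through $\tilde\varepsilon$, we may assume that $\tilde\varepsilon$ comes last. Let $L^\circ$ be the span of the other members. We now use \eqref{eqn:Orlov}, and apply Lemma \ref{lem:lattices}.\eqref{lat-3} to $S\times A$, to obtain
$$K_0(V)=\langle\pi^*L^\circ,\ \pi^*\tilde\varepsilon,\ \Psi L',\ \Psi L''\rangle.$$
For $u\in L'$ we have $\chi(\pi^*\tilde\varepsilon,\Psi u)=\chi(p^0,u)=\rk u$. By Lemma \ref{lem:lattices}, both $\langle\pi^*\tilde\varepsilon,\Psi L'\rangle$ and $\Psi L''$ have exceptional bases. Hence so does $K_0(V)$.
\end{proof}

\begin{theorem}\label{thm:example}
There is a rational variety $Y$ of dimension $135$ such that the integral motive of $Y$ is of Lefschetz type, $K_0(Y)$ has an exceptional basis, and every exceptional collection in $\D(Y)$ has length less than $\rk K_0(Y)$.
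\end{theorem}

\begin{proof}
Embed $V$ in $\PP^{11}$. Since $\dim\Flag(1,6;12)=41$, Theorem \ref{thm:main} applies with $m=128$. It gives a rational variety $Y$ of dimension $135$ whose motive is of Lefschetz type.

The lattice $K_0(Y)$ is a semiorthogonal sum of copies of $K_0(V)$ and of $K_0$ of a point. So it has an exceptional basis, and its rank is $h(Y)$. Finally, $\dft(Y)\ge\dft(V)>0$.
\end{proof}

\subsection{Quantum Cohomology}
Call a variety \emph{semisimple} if its big quantum cohomology is generically semisimple. We use two consequences of the decomposition theorems for quantum cohomology. A projective bundle is semisimple if and only if its base is \cite{IK}. A blowup along a smooth centre of codimension at least two is semisimple if and only if both the ambient variety and the centre are \cite{Iri}.

\begin{corollary}\label{cor:Dubrovin}
If either of the following statements holds for all rational varieties, then it holds for all varieties.
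\begin{enumerate}
\item A variety with a full exceptional collection is semisimple.
\item A semisimple variety has a full exceptional collection.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $S$ be any variety of positive dimension, and let $Z$, $Z'$ and $Y$ be as in the proof of Theorem \ref{thm:main}. The complete flag variety is a tower of projective bundles both over a point and over $Z$. So $Z$ is semisimple, and hence so is $Z'$. The construction of $Y$ now shows that $Y$ is semisimple if and only if $S$ is. By Theorem \ref{thm:main}, the same holds for the existence of a full exceptional collection.
\end{proof}

\end{document}
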